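\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\boldsymbol{\mathcal H}}
\newcommand{\KK}{\boldsymbol{\mathcal K}}
\newcommand{\XX}{\boldsymbol{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\hyd}{\mathrm{hyd}}
\newcommand{\kin}{\mathrm{kin}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Nt}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

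\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[Nonlinear fractional heat limit of the kinetic FPUT equation]{Nonlinear fractional heat limit of the phonon Boltzmann equation of the FPUT-$\beta$ chain and stability of its thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear phonon Boltzmann equation of the FPUT-$\beta$ chain on the line, near its thermal equilibrium (the singular Rayleigh--Jeans state). We construct global solutions uniformly in the Knudsen number and show that this equilibrium is asymptotically stable. For temperature variations of small but fixed size and ill-prepared data, we prove convergence to a nonlinear nonlocal heat equation of order $8/5$. Fluctuations whose size tends to zero, at any rate, converge to the fractional heat equation, which Mellet and Merino-Aceituno \cite{MM} had derived from the linearized model. The proof carries the sum of a kinetic and a hydrodynamic space, used by Gervais \cite{G} for Navier--Stokes limits, over to a collision operator without spectral gap.
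\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

The kinetic description of the weakly anharmonic Fermi--Pasta--Ulam--Tsingou chain with quartic potential is a cubic equation for the density of phonons $F(t,x,k)$, where $x\in\R$ and $k\in\T=\R/2\pi\Z$. Let $\omega(k)=|\sin(k/2)|$ and $v=\omega'$. In superdiffusive scaling, the energy per mode $e=\omega F$ solves
\begin{equation}\label{eq:kin}
\eps^{8/5}\partial_t e+\eps\, v\,\partial_x e=\CC[e].
\end{equation}
With $k_0=k$, $k_3=k_0+k_1-k_2$, $\omega_i=\omega(k_i)$, $e_i=e(k_i)$ and $(\sigma_0,\dots,\sigma_3)=(1,1,-1,-1)$, the collision operator is
\begin{equation}\label{eq:C}
\CC[e](k)=\omega_0\int_{\T^2}\delta(\omega_0+\omega_1-\omega_2-\omega_3)\sum_{i=0}^3\sigma_i\omega_i\prod_{l\ne i}e_l\ \dd k_1\dd k_2 .
\end{equation}
It vanishes on the Rayleigh--Jeans states $F=(\beta\omega+\gamma)^{-1}$. The thermal equilibrium of the chain is the one with $\gamma=0$, for which $e$ is constant and equal to the temperature. It is called singular because it contains infinitely many phonons. By homogeneity we normalize it to $e=1$.

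The collision frequency vanishes like $|k|^{5/3}$ for long waves \cite{Per,LS}. For this reason Fourier's law fails: Lukkarinen and Spohn \cite{LS} proved that the kinetic current correlation decays like $t^{-3/5}$. The law that replaces it was found for the linearized equation in \cite[Theorem 4.1]{MM}.

\begin{theo}[Mellet, Merino-Aceituno]\label{thm:MM}
The solution of the linearization of \eqref{eq:kin} at $e=1$, with fixed initial data in $L^2(\R\times\T)$, converges weakly as $\eps\to0$ to a function $\theta(t,x)$ which solves $\partial_t\theta+D(-\partial_x^2)^{4/5}\theta=0$ for some $D>0$.
\end{theo}

Fractional limits of linear kinetic equations are by now well understood \cite{MMM,JKO,BMP,BM}. The derivation of a nonlinear law from \eqref{eq:kin} itself is explicitly left aside in \cite{MM}, and the recent review \cite{GLMrev} presents the anomalous limit for the linearized problem only. Bricmont and Kupiainen \cite{BK} obtained a nonlinear heat equation from a phonon Boltzmann equation, but with a non-degenerate collision frequency, hence with normal diffusion.

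A second line of work deals with the nonlinear equation at $\eps=1$. Germain, La and Menegaki \cite{GLM} proved the stability of the non-singular states ($\gamma>0$) in the spatially homogeneous case. They also showed that the collision operator is unbounded on $L^p$ for $p<3$. Xiang \cite{X} obtained long-time existence near vacuum. Menegaki and Xiang \cite{MX} proved the stability of the non-singular states on the line, for perturbations that are orthogonal at every point to the kernel of the linearized operator. These results cover neither the thermal equilibrium nor the hydrodynamic limit. To our knowledge, global existence near $e=1$ was open even for $\eps=1$.

We settle both questions for small data. Our starting point is the work of Gervais \cite{G} on the Navier--Stokes limit of non-bilinear kinetic equations, which builds on \cite{BU,GL}. There, the solution is sought in the sum of a hydrodynamic space and a kinetic space, and the nonlinearity is handled as a source orthogonal to the collision invariants. The results of \cite{G} need a spectral gap and Hilbertian nonlinear estimates, and neither holds here. We keep the principle and construct two different spaces.

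\subsection{Notations and framework}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\eps\in(0,1]$, and $a\approx b$ if $a\lesssim b\lesssim a$. Suprema in the wave number are essential suprema. We set
$$h=\eps^{3/5},$$
which is the size of the wave numbers whose mean free path is macroscopic.

As in \cite{LS,MM,GLM}, the integral \eqref{eq:C} is taken over the non-trivial resonances. For $k,k_2\in[0,2\pi)$ these are given by
$$k_1=\frac{k_2-k}2+2\arcsin\Big(\tan\frac{|k_2-k|}4\cos\frac{k+k_2}4\Big)\mod 2\pi .$$
For $k,k_*\in[0,2\pi)$ let $F_\pm=(\cos\frac k2+\cos\frac{k_*}2)^2\pm4\,\omega(k)\omega(k_*)$, and
$$K_2=\frac2{\sqrt{F_+}},\qquad K_1=\frac{4\,\mathbf 1_{F_->0}}{\sqrt{F_-}},\qquad V(k)=\int_\T K_2(k,k_2)\dd k_2,\qquad \nu=\omega^2V .$$
Let $\E$ be the average, at fixed $k$, against the probability measure $V(k)^{-1}K_2(k,k_2)\dd k_2$. The meaning of \eqref{eq:C} is
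$$\CC[e]=\omega V\ \E\sum_{i}\sigma_i\omega_i\prod_{l\ne i}e_l .$$
We set $P_i\psi=\E\,\psi(k_i)$. Let $H=L^2(V\dd k)$, with inner product $\la\cdot,\cdot\ra$, linear in the first slot. We use the following results of Lukkarinen and Spohn.

\begin{itemize}
\item[\textbf{(C1)}] \cite[Lemmas 3.4 and 3.5]{LS} The measure $K_2\dd k_0\dd k_2$ is the measure $\delta(\omega_0+\omega_1-\omega_2-\omega_3)$ on the non-trivial resonances. It is therefore invariant under the exchanges $0\leftrightarrow1$, $2\leftrightarrow3$ and $(0,1)\leftrightarrow(2,3)$. One has $P_3=P_2$ and $P_i\psi=V^{-1}\int K_i(\cdot,k_*)\psi(k_*)\dd k_*$ for $i=1,2$.
\item[\textbf{(C2)}] \cite[Section 4]{LS} The function $\nu$ is even, $\nu\approx\omega^{5/3}$, and $\nu(k)/|k|^{5/3}\to\nu_0>0$ as $k\to0$.
\item[\textbf{(C3)}] \cite[Theorem 2.2 and Proposition 2.4]{LS} The operator $P=2P_2-P_1$ is compact and self-adjoint on $H$. The operator $\LL=I-P$ is non-negative and $\ker\LL=\operatorname{Span}\{1,\omega\}$.
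\end{itemize}

We denote by $\Pi$ the orthogonal projection of $H$ onto $\ker\LL$. By (C1), collisions conserve the energy and the number of phonons: for bounded $e$,
\begin{equation}\label{eq:cons}
\int_\T\CC[e]\dd k=\int_\T\frac{\CC[e]}{\omega}\dd k=0,\qquad\text{that is,}\qquad\Pi\,\frac{\CC[e]}{\omega V}=0 .
\end{equation}

\subsection{Statement of the main result}

We write the initial data as $e(0)=1+f_\ini$, set $\theta_\ini=\frac1{2\pi}\int f_\ini\dd k$ and $g_\ini=f_\ini-\theta_\ini$, and define
$$\|f_\ini\|_\eps=\sup_k\|f_\ini(\cdot,k)\|_{W^{2,4/3}(\R)}+\int_\T\|g_\ini(\cdot,k)\|_{W^{2,4/3}(\R)}\frac{\dd k}{\omega+h}.$$

The limit equation is the conservation law
\begin{equation}\label{eq:limit}
\partial_tT+\partial_x\JJ[T]=0,\qquad \JJ[T](x)=\frac1{4\pi}\int_0^\infty\big(E(x,q)-E(x,-q)\big)\dd q .
\end{equation}
Here $E(x,q)$ is the energy of the long waves $k=hq$. Together with a scalar field $s(x)$, it is determined by the temperature profile through
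\begin{equation}\label{eq:cell}
\begin{cases}
\frac12\sgn(q)\,\partial_xE=\nu_0|q|^{5/3}\,T^2(T-E)+2\nu_0|q|^{2/3}\,s\,T\,E, & q\in\R,\\[1mm]
\displaystyle\lim_{L\to\infty}\int_{|q|<L}\partial_xE\,\frac{\dd q}q=0 .
\end{cases}
\end{equation}
The field $s$ is proportional to a rescaled chemical potential. It enforces the second line, which expresses the conservation of the number of phonons.

Let $\B$ be the space of functions $\theta(x)$ with $\widehat\theta\in L^1$ and
$$\|\theta\|_\B=\sup_{R>0}R^{3/4}\max(R,R^{-1})^{3/100}\,\|\la\xi\ra\widehat\theta\|_{L^4(R<|\xi|<2R)}<\infty .$$
One has $W^{2,4/3}\subset\B\subset C^1_b$. Proposition \ref{prop:limit} provides $\delta_1>0$ such that \eqref{eq:cell} has a unique small solution whenever $\|T-1\|_\B\le\delta_1$. This defines $\JJ[T]$.

\begin{theo}[Stability and hydrodynamic limit]\label{thm:main}
There is $\delta>0$, independent of $\eps$, with the following properties.

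\medskip\noindent
\textbf{(1) Global solutions and stability.} Let $\eps\in(0,1]$ and $\|f_\ini\|_\eps\le\delta$. Then \eqref{eq:kin} has a global positive solution $e^\eps$, unique among solutions that are bounded on bounded time intervals. It satisfies
$$\|e^\eps-1\|_{L^\infty_{t,x,k}}\lesssim\|f_\ini\|_\eps,\qquad \lim_{t\to\infty}\|e^\eps(t,\cdot,k)-1\|_{L^\infty_x}=0\quad\text{for a.e. }k .$$

\noindent
\textbf{(2) Nonlinear hydrodynamic limit.} Let $\|f^\eps_\ini\|_\eps\le\delta$, with $\theta_\ini$ independent of $\eps$, and let $T^\eps=\frac1{2\pi}\int e^\eps\dd k$. For every $t_*>0$,
\begin{equation}\label{eq:loceq}
\int_\T\|e^\eps-T^\eps\|_{L^2(0,t_*;L^\infty_x)}\dd k\le C(t_*)\,\eps^{3/5}(1+|\log\eps|).
\end{equation}
As $\eps\to0$, $T^\eps$ converges locally uniformly on $[0,\infty)\times\R$. Its limit $T$ is the unique continuous distributional solution of \eqref{eq:limit} with $T(0)=1+\theta_\ini$ and $\sup_t\|T(t)-1\|_\B\le\delta_1$.

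\medskip\noindent
\textbf{(3) Vanishing fluctuations.} Let $e^\eps(0)=1+\alpha_\eps f^\eps_\ini$, where $0<\alpha_\eps\to0$, $\|f^\eps_\ini\|_\eps$ is bounded, and the mean $\theta_\ini$ of $f_\ini^\eps$ is independent of $\eps$. Then $(T^\eps-1)/\alpha_\eps$ converges locally uniformly to the solution of
\begin{equation}\label{eq:frac}
\partial_t\theta+D(-\partial_x^2)^{4/5}\theta=0,\qquad\theta(0)=\theta_\ini,\qquad D=\frac3{20}\,(2\nu_0)^{-3/5}\,\frac{\cos^2(\pi/5)}{\sin(\pi/5)},
\end{equation}
and \eqref{eq:loceq} holds with an additional factor $\alpha_\eps$ on the right.
\end{theo}

\begin{rem}
For $\eps=1$ the second term of $\|f_\ini\|_\eps$ is controlled by the first. The stability statement therefore needs no orthogonality condition, no regularity in $k$ and no vanishing at $k=0$. Part (2) covers local equilibria $e(0)=1+\theta_\ini(x)$. It also covers ill-prepared data of small fixed size, for instance when $\|g_\ini(\cdot,k)\|_{W^{2,4/3}}=O(\omega^a)$ for some $a>0$.
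\end{rem}

\begin{rem}
Linearizing \eqref{eq:cell} at a constant temperature $\overline T$ amounts to replacing $\nu_0$ by $\nu_0\overline T{}^2$. This gives the diffusivity $D\,\overline T{}^{-6/5}$, which is the temperature dependence found in \cite{MM}.
\end{rem}

\begin{rem}
We do not treat large temperature variations, and we obtain no rate for $T^\eps\to T$. The theorem concerns the kinetic equation and makes no claim on its derivation from the chain.
\end{rem}

\subsection{Idea of the proof}

We write $\omega(e-1)=\omega\theta+S+w$, where $\theta$ and $S$ do not depend on $k$. Since $\CC$ vanishes on constants, each nonlinear term contains a factor $S$ or $w$ multiplied by bounded functions. The problem thus reduces to estimating $(S,w)$ by the source, without loss, in spaces that are stable under multiplication by the solution.

We use two such spaces, both defined by the space-time Fourier transform. The hydrodynamic one is integrable in the time frequency and $L^4$ in the space frequency. It contains the slow evolution, but no jump in time. In the kinetic one the two exponents are exchanged, and it contains the initial layer and the ballistic waves that this layer emits. In both, a weight in $k$ plays the role of regularity, because the frequency $R$ is governed by the phonons with $|k|\approx R^{3/5}$. The limit is identified by zooming in on the time scale $h$ and proving that the resulting problem has only one small solution.

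Several tools come from earlier work. The operator $P$ is that of \cite{LS}, and the role of $S$ was discovered in \cite{MM}. The reduction of the resolvent to a matrix on $\ker\LL$ goes back to \cite{EP}, and is used for $\gamma>0$ in \cite{MX}. Lemma \ref{lem:major} is a resolvent form of the double iteration of \cite{Vid,Guo}. The Wiener algebra is used for kinetic equations in \cite{DLSS}, and restrictions of space-time Fourier norms come from \cite{Bo}.

\subsection{Outline of the paper}

Section \ref{scn:main} sets up the spaces, states the three main propositions, and deduces Theorem \ref{thm:main}. The proposition on the linearized equation is proved in Section \ref{scn:lin}, and the one on the limit problem in Section \ref{scn:lim}. The appendix contains the bounds on the collision kernels.

\section{The hydrodynamic limit theorem}\label{scn:main}

Unless stated otherwise we use the microscopic variables $(t/\eps^{8/5},x/\eps)$, still denoted $(t,x)$. The fluctuation $f=e-1$ then has initial data $f_\ini(\eps x,k)$ and solves
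\begin{equation}\label{eq:lin}
(\partial_t+v\partial_x)f=\omega V\big(n-\LL(\omega f)\big)
\end{equation}
with $n=\NN(f):=\CC[1+f]/(\omega V)+\LL(\omega f)$.

Let $\widehat u(\tau,\xi)$ be the Fourier transform of a complex-valued function $u$ on $\R^2$. \emph{In microscopic variables, every norm or integral in $\xi$ is taken after multiplication by the weight $\la\xi/\eps\ra$, which we do not display.} We define
$$\|u\|_\cA=\|\widehat u\|_{L^1_{\tau,\xi}},\qquad\|u\|_{Y_\hyd}=\int\|\widehat u(\tau,\cdot)\|_{L^1_\xi\cap L^4_\xi}\dd\tau,\qquad\|u\|_{Y_\kin}=\int\|\widehat u(\cdot,\xi)\|_{L^2_\tau\cap L^4_\tau}\dd\xi .$$
The symbol $\star$ stands for $\hyd$ or $\kin$. The space $\cA$ is an algebra, and Minkowski's inequality gives
\begin{equation}\label{eq:module}
\|uu'\|_{Y_\star}\lesssim\|u\|_\cA\|u'\|_{Y_\star}.
\end{equation}
The weights associated with the two regimes are
$$W_\kin(y)=y^{-1/4},\qquad W_\hyd(y)=y^{-1/4}\min(y/h,h/y)^{1/20}.$$
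Both satisfy
\begin{equation}\label{eq:W}
W(y)\le y^{-1/4},\qquad (y/y')^{1/5}\le W(y')/W(y)\le(y/y')^{3/10}\quad\text{for }y'\le y .
\end{equation}
As a function of $k$, $W$ means $W(\omega(k))$. It belongs to $H$ because $\frac35+\frac13<1$. For $u=u(t,x,k)$ we set
$$\|u\|_\star=\sup_k\,\|u(k)\|_{Y_\star}/W_\star(\omega).$$
These norms define the hydrodynamic space $\HH$ and the kinetic space $\KK$. By Lemma \ref{lem:kernel}, $P_1$ and $P_2$ are bounded on both, and so is $\Pi$. The sources will be taken in the Banach space
$$\XX=(\HH+\KK)|_{t>0},\qquad\|n\|_{\XX}=\inf\big\{\|n^\hyd\|_\hyd+\|n^\kin\|_\kin\ :\ n=n^\hyd+n^\kin\text{ for }t>0\big\}.$$

Let $\kappa=\min(1,|\tau|+|\xi|)^{3/5}$ and $\DD=\{1,\frac12,\frac14,\dots\}$. For $y\in\DD$, the function $u_y$ is obtained by restricting $\widehat u$ to $\{y/2<\kappa\le y\}$. We write $u_{\le\omega}$ and $u_{>\omega}$ for the sums of $u_y$ over $y\le\omega$ and $y>\omega$. By H\"older's inequality and \eqref{eq:W},
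\begin{equation}\label{eq:bern}
\|u_y\|_\cA\lesssim y^{5/4}\|u_y\|_{Y_\star}\quad(y\le\tfrac12),\qquad\qquad\sum_{y\in\DD}\min\big(1,(y/\omega)^{2/3}\big)W(y)\lesssim W(\omega).
\end{equation}

Finally we define the norm of solutions. Let $f$ be defined for $t>0$. Then $\Nt f$ is the infimum of the numbers $a$ for which $f$ has an extension to $t\in\R$ with $\sup_k\|f(k)\|_\cA\le a$, and a decomposition
\begin{equation}\label{eq:dec}
\omega f=\omega\theta+S+w\quad\text{for }t>0,\qquad(\theta,S,w)=\sum_\star(\theta^\star,S^\star,w^\star),
\end{equation}
in which $\theta^\star,S^\star\in\cA$ are independent of $k$, have spectrum in $\{\kappa\le\frac12\}$, and
\begin{equation}\label{eq:decb}
y\|\theta^\star_y\|_{Y_\star}+\|S^\star_y\|_{Y_\star}\le aW_\star(y),\qquad\|w^\star\|_\star\le a,\qquad\|\theta_y^\kin\|_\cA\le a\,y^{1/2}.
\end{equation}
Since $\sum_yy^{1/4}W_\hyd(y)\lesssim1$, it follows from \eqref{eq:bern} and \eqref{eq:decb} that
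\begin{equation}\label{eq:decc}
\|\theta^\star\|_\cA\lesssim a,\qquad\|S_y^\star\|_\cA\lesssim ay,\qquad\|S^\star_{\le\omega}\|_\cA\lesssim a\omega,\qquad\|S^\star_{>\omega}\|_{Y_\star}\lesssim aW_\star(\omega).
\end{equation}
We always write $g=f-\theta$. Thus $\sup_k\|g(k)\|_\cA\lesssim a$, and $\omega g=S+w$ for $t>0$.

\subsection{The main estimates}

Initial data are also split into two regimes. For $\theta_\circ(x)$ with $\widehat\theta_\circ\in L^1$ supported in $|\xi|\le1$, and for $g_\circ(x,k)$, let
\begin{align*}
\|\theta_\circ\|_{Z_\hyd}&=\sup_{y\in\DD}\frac{y}{W_\hyd(y)}\|\widehat\theta_\circ\|_{L^4(y/2<|\xi|^{3/5}\le y)},\\
\|g_\circ\|_{Z_\kin}&=\sup_k\|\widehat g_\circ(k)\|_{L^1_\xi}+\sup_{y\in\DD}\int_{|\xi|\le y^{5/3}}\bigg(\int_{\omega>y}|\widehat g_\circ|\frac{\dd k}\omega+y^{-3/4}\Big|\int_\T\widehat g_\circ\dd k\Big|\bigg)\dd\xi .
\end{align*}

\begin{prop}[Linear estimate]\label{prop:lin}
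Let $\theta_\circ\in Z_\hyd$, $g_\circ\in Z_\kin$, and $n\in\XX$ with $\Pi n=0$. Equation \eqref{eq:lin} has a unique bounded solution on $t>0$ with $f(0)=\theta_\circ+g_\circ$, and
$$\Nt f\lesssim\|\theta_\circ\|_{Z_\hyd}+\|g_\circ\|_{Z_\kin}+\|n\|_{\XX}.$$
\end{prop}

This is proved in Section \ref{scn:lin}.

\begin{prop}[Nonlinear estimate]\label{prop:nl}
If $\Nt f,\Nt{f'}\le1$, then $\Pi\NN(f)=0$ and
$$\|\NN(f)-\NN(f')\|_{\XX}\lesssim\big(\Nt f+\Nt{f'}\big)\Nt{f-f'} .$$
\end{prop}

\begin{proof}
The orthogonality follows from \eqref{eq:cons}. Write $e_l=1+\theta+g_l$. Since $\sum_i\sigma_i\omega_i=0$,
$$\sum_i\sigma_i\omega_i\prod_{l\ne i}e_l=-\sum_{I\subsetneq\{0,1,2,3\}}(1+\theta)^{3-|I|}\Big(\sum_{j\in I}\sigma_j\omega_j\Big)\prod_{l\in I}g_l .$$
We insert $\omega_jg_j=S+w_j$ and use $\sum_j\sigma_j=0$. This gives
\begin{equation}\label{eq:exp}
\frac{\CC[1+f]}{\omega V}=-(1+\theta)^2\LL w-(1+\theta)\,\E\sum_{j\ne l}\sigma_j(S+w_j)g_l-\E\sum_{l<l'}\ \sum_{j\ne l,l'}\sigma_j(S+w_j)g_lg_{l'} .
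\end{equation}
As $\LL(\omega f)=\LL w$, the function $\NN(f)$ is given by the same formula with $(1+\theta)^2$ replaced by $2\theta+\theta^2$.

Take two decompositions, of sizes $a$ and $a'$. We claim that $\|Sg'\|_{\XX}\lesssim aa'$. For each $k$ and $t>0$,
\begin{equation}\label{eq:para}
Sg'=S_{>\omega}\,g'+\frac{S_{\le\omega}}\omega\,(S'_{>\omega}+w')+\frac1\omega\sum_{y,y'\le\omega}S_yS'_{y'} .
\end{equation}
The first two terms are bounded by \eqref{eq:module} and \eqref{eq:decc}, with $g'$ and $S_{\le\omega}/\omega$ placed in $\cA$. In the last one we place the factor with the smaller index in $\cA$, and split the other into its two regimes. The resulting $Y_\star$ norm is at most $Caa'\omega^{-1}\sum_{y\le\omega}yW_\star(y)\lesssim aa'W_\star(\omega)$. This proves the claim.

Every term of $\NN(f)$ is at least quadratic. It is the average of $w_j$ or of $Sg_l$, multiplied by factors in $\cA$. Moreover $\E\,W_\star(\omega_j)\lesssim W_\star(\omega)$ for $j=0,\dots,3$ by Lemma \ref{lem:kernel}. Each term is therefore a bounded multilinear map from decompositions to $\XX$. Given decompositions of $f$ and $f-f'$, we decompose $f'$ by subtraction, and the estimate follows by multilinearity.
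\end{proof}

We now describe the limit problem. It is convenient to add to \eqref{eq:cell} a fast time $r\in\R$, with dual variable $\tau$. For a function $u(r,x)$ whose Fourier transform is a measure, set
$$\|u\|_{\cA_0}=\int\la\xi\ra\dd|\widehat u|,\qquad\|u\|_{Y_0}=\sup\Big\{\int\zeta\,\la\xi\ra\dd|\widehat u|\ :\ 0\le\zeta\in C_c(\R^2),\ \sup_\tau\|\zeta(\tau,\cdot)\|_{L^{4/3}}\le1\Big\}.$$
The second norm extends $\|\la\xi\ra\widehat u\|_{L^1_\tau L^4_\xi}$ to measures, and it controls $\|u\|_{L^\infty}$. Both norms are lower semicontinuous for the convergence of tempered distributions.

In this setting $\kappa=(|\tau|+|\xi|)^{3/5}$, the blocks $u_y$ are indexed by $y\in2^\Z$, and the weight is $W_0(y)=y^{-1/4}\min(y,1/y)^{1/20}$. We write $\|w\|_0=\sup_q\|w(q)\|_{Y_0}/W_0(|q|)$. For a function of $x$ alone, $\|\theta\|_\B\approx\sup_yy\|\theta_y\|_{Y_0}/W_0(y)$.

Let $\theta\in\B$. A \emph{profile} of $\theta$ is a pair $s=\sum_ys_y(r,x)$, $f(r,x,q)$ such that, with $g=f-\theta$ and $w=\frac{|q|}2g-s$,
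\begin{gather}
\big(\partial_r+\tfrac12\sgn(q)\partial_x\big)f=2\nu_0|q|^{2/3}(n-w),\qquad\lim_{L\to\infty}\int_{|q|<L}\frac{n-w}{|q|^{1/3}}\dd q=0\ \text{ in }\mathcal S'(\R^2),\label{eq:fast}\\
n=-(2\theta+\theta^2)w+(1+\theta)\,sg .\label{eq:fastn}
\end{gather}
Its \emph{size} is $\sup_y\|s_y\|_{Y_0}/W_0(y)+\|w\|_0+\sup_q\|f(q)\|_{\cA_0}$. Its \emph{flux} is $\frac1{4\pi}\int_0^\infty(f(q)-f(-q))\dd q$. If the size is finite, this integral converges absolutely, because the integrand is bounded and equals $2(w(q)-w(-q))/q$. For profiles independent of $r$, the system \eqref{eq:fast}--\eqref{eq:fastn} is exactly \eqref{eq:cell} with $T=1+\theta$ and $E=1+f$.

\begin{prop}[The limit problem]\label{prop:limit}
There are $\delta_0\ge\delta_1>0$ such that the following holds.
\begin{itemize}
\item[(a)] If $\|\theta\|_\B\le\delta_1$, then $\theta$ has exactly one profile of size at most $\delta_0$. It is independent of $r$. Its flux is by definition $\JJ[1+\theta]$.
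\item[(b)] If \eqref{eq:fastn} is replaced by $n=0$, then every $\theta\in\B$ has exactly one profile of finite size. It is independent of $r$, and the $x$-derivative of its flux is $D(-\partial_x^2)^{4/5}\theta$.
\item[(c)] For given initial data, \eqref{eq:limit} has at most one continuous solution with $\sup_t\|T(t)-1\|_\B\le\delta_1$.
\end{itemize}
\end{prop}

This is proved in Section \ref{scn:lim}.

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Estimate of the initial data}
By the Hausdorff--Young and H\"older inequalities, a function $u$ of the macroscopic variable satisfies
$$\|\la\xi\ra^2\widehat u\|_{L^4}\lesssim\|u\|_{W^{2,4/3}},\qquad\|\la\xi\ra\widehat u\|_{L^1(|\xi|\le R)}\lesssim\min(1,R^{3/4})\|u\|_{W^{2,4/3}} .$$
Passing from $u(x)$ to $u(\eps x)$ preserves the $L^1_\xi$ norm and multiplies the $L^4_\xi$ norm by $h^{-5/4}$. The microscopic frequency $y^{5/3}$ corresponds to $R=(y/h)^{5/3}$.

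Let $\theta_\circ$ be the part of $\theta_\ini(\eps x)$ with frequencies $|\xi|\le1$. Its $L^4$ norm on the block $y$ is at most $C\|f_\ini\|_\eps$ times
$$h^{-5/4}\min\big(1,(h/y)^{5/3}\big)\le W_\hyd(y)/y .$$
The rest of $\theta_\ini(\eps x)$ contributes only to the first term of the $Z_\kin$ norm. The function $g_\ini(\eps x,k)$ has zero mean in $k$. For $\omega>y$, its $L^1$ norm on $|\xi|\le y^{5/3}$ is at most $C\min(1,\omega/h)\|g_\ini(k)\|_{W^{2,4/3}}$. Hence $f_\ini(\eps x,k)=\theta_\circ+g_\circ$ with
$$\|\theta_\circ\|_{Z_\hyd}+\|g_\circ\|_{Z_\kin}\lesssim\|f_\ini\|_\eps .$$

\subsubsection{Proof of existence}
Consider the ball $\{n\in\XX:\Pi n=0,\ \|n\|_{\XX}\le\|f_\ini\|_\eps\}$. For $n$ in this ball, let $f_n$ be the solution given by Proposition \ref{prop:lin}. By Propositions \ref{prop:lin} and \ref{prop:nl},
$$\|\NN(f_n)\|_{\XX}\lesssim\|f_\ini\|_\eps^2,\qquad\|\NN(f_n)-\NN(f_{n'})\|_{\XX}\lesssim\delta\|n-n'\|_{\XX}.$$
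For small $\delta$, the map $n\mapsto\NN(f_n)$ is thus a contraction of the ball. Its fixed point gives a solution $e^\eps=1+f$ of \eqref{eq:kin} with
\begin{equation}\label{eq:unif}
\Nt f\lesssim\|f_\ini\|_\eps,\qquad\|\NN(f)\|_{\XX}\lesssim\|f_\ini\|_\eps^2 .
\end{equation}
This implies the $L^\infty$ bound. Since $f(k)\in\cA$, the Riemann--Lebesgue lemma gives the decay as $t\to\infty$.

\subsubsection{Proof of uniqueness}
The function $\omega V$ is bounded, so $\CC$ is Lipschitz on bounded subsets of $L^\infty$. Uniqueness follows by integrating along characteristics and applying Gr\"onwall's lemma. In particular $e^\eps$ is real, and it is positive for small $\delta$. This proves (1).

\subsubsection{Proof of convergence}
We return to macroscopic variables and set $k=hq$ with $|q|<\pi/h$. We fix a decomposition \eqref{eq:dec} of size $O(\delta)$. We put $s=S/h$ and $G=\CC[e^\eps]/(h\omega V)$, and from now on $w$ stands for $w/h$. All these functions depend on $\eps$. Let
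$$\omega_h=\omega(hq)/h,\qquad v_h=v(hq),\qquad a_h=h^{-2/3}(\omega V)(hq),\qquad\ell_h=1+|\log h| .$$
By (C2), $\omega_h\approx|q|$ and $a_h\approx|q|^{2/3}$, and $(\omega_h,v_h,a_h)\to(\frac12|q|,\frac12\sgn q,2\nu_0|q|^{2/3})$. The equation becomes
\begin{equation}\label{eq:macro}
(h\partial_t+v_h\partial_x)f=a_hG,\qquad\omega_hg=s+w .
\end{equation}
By \eqref{eq:unif}, $G$ splits into $G^\hyd+G^\kin$ with the same bounds as $w$. We denote by $\|\cdot\|_*$ the norm of $L^2(0,t_*;L^\infty_x)$. Constants in estimates on $(0,t_*)$ may depend on $t_*$.

\medskip\noindent
\emph{Step 1: the two regimes after rescaling.}
For any $t_0$, set $t=t_0+hr$. The variables $(r,x)$ are, up to a translation, $\eps$ times the microscopic ones. This change of variables multiplies the $L^1_\tau L^4_\xi$ norm by $h^{5/4}$, and $h^{1/4}W_\hyd(hy)=W_0(y)$. Hence, in the variables $(r,x)$,
\begin{equation}\label{eq:hydb}
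\sup_y\frac{y\|\theta_y^\hyd\|_{Y_0}+\|s^\hyd_y\|_{Y_0}}{W_0(y)}+\|w^\hyd\|_0+\|G^\hyd\|_0+\sup_q\|f(q)\|_{\cA_0}\lesssim\delta .
\end{equation}
In particular $\|\theta^\hyd(t)\|_\B\lesssim\delta$ for every $t$, and $|w^\hyd|+|G^\hyd|\lesssim|q|^{-1/4}$. Moreover $\|s_y^\hyd\|_{L^\infty}\lesssim\min(1,y^{5/4})W_0(y)$, which is summable. As each block has compact spectrum, the family $s^\hyd$ is bounded and equicontinuous in $(r,x)$.

For the kinetic parts we use $\|u\|_*\lesssim\min(\|u\|_\cA,h^{4/3}\|u\|_{Y_\kin})$. We apply the first bound to $S^\kin_y$ for $y\le h^{7/6}$ and to $\theta^\kin_y$ for $y\le h$, and the second bound to everything else. This gives
\begin{equation}\label{eq:kinb}
\|\theta^\kin\|_*+\|s^\kin\|_*+|q|^{1/4}\big(\|w^\kin(q)\|_*+\|G^\kin(q)\|_*\big)\lesssim h^{1/24}.
\end{equation}
Altogether,
\begin{equation}\label{eq:sum}
\|s\|_*\lesssim1,\qquad\|w(q)\|_*\lesssim|q|^{-1/4},\qquad\|g(q)\|_*\lesssim\min(1,|q|^{-1}).
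\end{equation}

\noindent
\emph{Step 2: compactness of the temperature.}
We have $T^\eps-1-\theta=\frac h{2\pi}\int g\dd q$. By \eqref{eq:sum} its $\|\cdot\|_*$ norm is $O(h\ell_h)$, and \eqref{eq:loceq} follows. By \eqref{eq:cons} and the oddness of $v_h$,
\begin{equation}\label{eq:flux}
\partial_tT^\eps+\partial_xj^\eps=0,\qquad 2\pi j^\eps=\int_{|q|<1}v_h\,g\dd q+\int_{|q|>1}\frac{v_h\,w}{\omega_h}\dd q,\qquad\|j^\eps\|_*\lesssim1 .
\end{equation}
The functions $T^\eps$ are uniformly bounded and Lipschitz in $x$ by \eqref{eq:hydb}. By \eqref{eq:flux}, their averages against a test function of $x$ are uniformly $\frac12$-H\"older on $[0,t_*]$. They are therefore equicontinuous, and a subsequence converges locally uniformly to some $T$ with $T(0)=1+\theta_\ini$. Since $\theta^\hyd\to T-1$ in $L^1_{\rm loc}$, lower semicontinuity gives $\sup_t\|T(t)-1\|_\B\lesssim\delta$.

\medskip\noindent
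\emph{Step 3: the collision term for long waves.}
Define $n$ from $(\theta,s,w,g)$ by \eqref{eq:fastn}, and let $\varrho=G-(n-w)$. In the second term of \eqref{eq:exp}, the coefficient of $Sg_0$ is $-(1+\theta)\sum_{j\ne0}\sigma_j=1+\theta$. Hence $\varrho$ is a sum of averages of bounded factors multiplied by one of $w_l$, $sg_l$, $w_0g_l$, with $l\ne0$. For $l\ne0$ and $q_l=k_l/h$, Lemma \ref{lem:kernel} gives $\E|q_l|^{-1/4}\lesssim h^{1/6}|q|^{-1/12}$. By \eqref{eq:sum},
$$\|\varrho(q)\|_{L^1(0,t_*;L^\infty_x)}\lesssim h^{1/6}|q|^{-1/12}\big(1+|q|^{-1/4}\big).$$
We gather all the errors in one function of time:
$$R^\eps(t)=\|s^\kin\|_{L^\infty_x}+\ell_h\|T^\eps-1-\theta\|_{L^\infty_x}+h\ell_h\|j^\eps\|_{L^\infty_x}+\int\frac{\|(w^\kin,G^\kin,\varrho)(q)\|_{L^\infty_x}}{|q|^{1/3}+|q|}\dd q .$$
We have shown that $R^\eps\to0$ in $L^1(0,t_*)$ for every $t_*$. By Fubini's theorem and a diagonal extraction, we may assume that for a.e.\ $t_0>0$,
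\begin{equation}\label{eq:good}
R^\eps(t_0+h\,\cdot)\to0\quad\text{in }L^1_{\rm loc}(\R).
\end{equation}

\noindent
\emph{Step 4: the fast time scale.}
Fix such a $t_0$ and use the variables $(r,x)$. Then $\theta$ is bounded and converges in $L^1_{\rm loc}$ to $\overline\theta=T(t_0,x)-1$. From any subsequence we can extract another along which $s^\hyd\to\overline s$ locally uniformly and $f\rightharpoonup\overline f$ weakly-$*$ in $L^\infty$. By \eqref{eq:good}, $s\to\overline s$ in $L^1_{\rm loc}$.

Define $\overline g,\overline w,\overline n$ from $(\overline\theta,\overline s,\overline f)$ as for a profile. Each product in $n$ contains only one factor that does not converge strongly, so $G\to\overline n-\overline w$ in distributions. Thus \eqref{eq:macro} gives the first equation of \eqref{eq:fast}. By \eqref{eq:hydb} and lower semicontinuity, applied after averaging in $q$, the size of $(\overline s,\overline f)$ is $O(\delta)$.

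We now check the constraint in \eqref{eq:fast}. By \eqref{eq:cons}, $\int a_hG\dd q/\omega_h=0$. Let $L\ge1$ and use \eqref{eq:macro} for $|q|>L$, with $f=\theta+g$. As $v_h$ is odd,
$$\int_{|q|<L}\frac{a_hG}{\omega_h}\dd q=-c_h\partial_r\theta-\partial_r\int_{|q|>L}\frac g{\omega_h}\dd q-\partial_x\int_{|q|>L}\frac{v_hg}{\omega_h}\dd q,\qquad c_h=\int_{|q|>L}\frac{\dd q}{\omega_h}\lesssim\ell_h .$$
The term $c_h\partial_r\theta=c_h\partial_r(1+\theta-T^\eps)-c_hh\,\partial_xj^\eps$ tends to zero in distributions by \eqref{eq:good}. Since $g=(s+w)/\omega_h$, the last two integrals are $O(L^{-1}+R^\eps)$. The left-hand side converges to $4\nu_0\int_{|q|<L}|q|^{-1/3}(\overline n-\overline w)\dd q$; the region near $q=0$ is controlled by $|G^\hyd|\lesssim|q|^{-1/4}$ and \eqref{eq:good}. This limit is therefore a sum of derivatives of functions bounded by $C/L$, which proves the constraint.

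So $(\overline s,\overline f)$ is a profile of $\overline\theta$. For small $\delta$ it is the unique one of Proposition \ref{prop:limit}(a). In \eqref{eq:flux}, the region $|q|>L$ contributes $O(L^{-1/4}+R^\eps)$. Hence $j^\eps(t_0+hr,x)$ converges in distributions to the flux $\JJ[T(t_0)](x)$. This limit does not depend on the last extraction.

\medskip\noindent
\emph{Step 5: conclusion.}
Let $\chi,\phi\in C_c^\infty(\R)$ with $\int\chi=1$. For a.e.\ $t_0>0$,
$$\iint j^\eps(t_0+hr,x)\chi(r)\phi(x)\dd r\dd x\longrightarrow\int\JJ[T(t_0)]\,\phi\dd x .$$
The left-hand side is bounded in $L^2_{\rm loc}(\mathrm dt_0)$, so the convergence holds in distributions in $t_0$. A mollification at scale $h$ does not change distributional limits. Therefore $j^\eps\rightharpoonup\JJ[T]$, and $T$ solves \eqref{eq:limit}. By Proposition \ref{prop:limit}(c) the whole family converges. This proves (2).

For (3), the bounds \eqref{eq:unif} read $\Nt{f/\alpha_\eps}\lesssim1$ and $\|\NN(f)/\alpha_\eps\|_{\XX}\lesssim\alpha_\eps$. We apply Steps 1--5 to $f/\alpha_\eps$, taking $n=0$ in Step 3. The error is then $\varrho=Pw+\NN(f)/(h\alpha_\eps)$, and
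$$\|\varrho(q)\|_*\lesssim h^{1/6}|q|^{-1/12}+\alpha_\eps|q|^{-1/4}.$$
In Step 4 we use Proposition \ref{prop:limit}(b), which requires no smallness. The limit is bounded in $\B$ and solves \eqref{eq:frac}, and such a solution is unique by Fourier transform. \qed

\section{The linearized equation}\label{scn:lin}

In this section we prove Proposition \ref{prop:lin}. We identify functions with their Fourier transforms and omit the hats.

\subsection{The resolvent at a fixed frequency}

Fix $\xi\ne0$ and $\lambda$ with $\re\lambda\ge0$; eventually $\lambda=i\tau$. Set
$$z=\lambda+iv\xi,\qquad m=\frac\nu{z+\nu},\qquad\mu=1-m,\qquad\kappa=\min(1,|\lambda|+|\xi|)^{3/5},\qquad d=\min(1,|\lambda|)+\kappa^{8/3}.$$
Then $|m|\le1$ and
\begin{equation}\label{eq:mu}
|\mu|\lesssim\min\big(1,(\kappa/\omega)^{5/3}\big).
\end{equation}
For $\psi=\omega f$, equation \eqref{eq:lin} on the whole time line reads $\psi=mP\psi+mn$.

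Let $P'=P-\Pi$. By (C3), $I-P'\ge c>0$ on $H$. Multiplication by $z/\nu$ is maximal accretive, so $z/\nu+I-P'$ has an inverse of norm at most $1/c$. Consequently
$$J:=(I-mP')^{-1}=I+(z/\nu+I-P')^{-1}P'$$
is bounded on $H$ uniformly in $(\lambda,\xi)$. It is holomorphic in $\re\lambda>0$ and strongly continuous in $\re\lambda\ge0$, because multiplication by $m$ is.

\begin{lem}\label{lem:major}
There is a symmetric, positivity preserving operator $\overline J$, independent of $(\lambda,\xi)$, such that $|J\varphi|\le\overline J|\varphi|$ pointwise and $\overline JW_\star\lesssim W_\star$.
\end{lem}

\begin{proof}
With the notation of Lemma \ref{lem:kernel}, let $P^\sharp=2P_2^\sharp-P_1^\sharp$, $\overline P{}^\sharp=2P_2^\sharp+P_1^\sharp$ and $P^\flat=P'-P^\sharp$. The operator $P^\flat$ has a bounded kernel with respect to the finite measure $V\dd k$. Since $\overline P{}^\sharp W\le W/2$, Schur's test shows that $\overline P{}^\sharp$ has norm at most $\frac12$ on $H$. Thus $R=(I-mP^\sharp)^{-1}$ is dominated by $\overline R=\sum_{j\ge0}(\overline P{}^\sharp)^j$, and $\overline RW\le2W$. Applying the resolvent identity twice,
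$$J=R+Rm\,(P^\flat+P^\flat JmP^\flat)\,R .$$
The operator in parentheses is uniformly bounded from $L^1(V\dd k)$ to $L^\infty$. We may therefore take $\overline J\varphi=\overline R\varphi+C\la\varphi,\overline R1\ra\overline R1$. Finally $\overline R1\le2W/W(1)$ and $\la\overline RW,1\ra\lesssim W(1)$, so $\overline JW\lesssim W$.
\end{proof}

By Minkowski's inequality, $J$ acts boundedly on $\HH$ and on $\KK$. By symmetry of the majorants, $J$, $P$ and $\Pi$ extend boundedly to $L^1(W_\star V\dd k)$. Since $W_\star\in H$, any $u$ with $\|u\|_\star<\infty$ lies in that space for a.e.\ $(\tau,\xi)$. The identities below are understood in this sense.

For $p=S+\theta\omega\in\ker\LL$, define
$$Mp=\Pi J(\mu p),\qquad|p|_d^2=\kappa^{2/3}|S|^2+d\,|\theta|^2 .$$

\begin{lem}\label{lem:M}
For $p,p'\in\ker\LL$, one has $|\la Mp,p\ra|\gtrsim|p|_d^2$ and $|\la Mp,p'\ra|\lesssim|p|_d|p'|_d$.
\end{lem}

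\begin{proof}
Let $|p|_0^2=\kappa^{2/3}|S|^2+\kappa^{8/3}|\theta|^2$. We first show that $\|\mu p\|_H\approx|p|_0$. The upper bound follows from \eqref{eq:mu}. On the set $\kappa/4\le\omega\le\kappa/2$ we have $|v|\gtrsim1$, hence $|z(k)|+|z(-k)|\gtrsim|\lambda|+|\xi|\gtrsim\nu$, and so $|\mu(k)|+|\mu(-k)|\gtrsim1$. Since $p$ and $V$ are even, integration over this set gives the lower bound.

Let $u=J(\mu p)$. Dividing $u-mP'u=\mu p$ by $m$ gives $(z/\nu)(p-u)=(I-P')u$. We take the inner product with $p-u$ and use $\re z\ge0$ and $P'p=0$:
\begin{equation}\label{eq:coer}
\re\la Mp,p\ra=\re\la u,p\ra\ge\la(I-P')u,u\ra\gtrsim\|u\|_H^2\gtrsim\|\mu p\|_H^2\gtrsim|p|_0^2 .
\end{equation}
As $M$ is uniformly bounded, this proves the lemma when $|\lambda|+|\xi|\ge1$.

Assume now that $|\lambda|+|\xi|=\kappa^{5/3}\le1$. Since $\Pi P'=0$,
\begin{equation}\label{eq:PiJ}
\Pi J=\Pi+\Pi mP'J=\Pi-\Pi\mu P'J .
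\end{equation}
Hence $\la Mp,p'\ra=\la\mu p,p'\ra+O(|p|_0|p'|_0)$. We use \eqref{eq:mu}, the identity $\nu\mu=z-z\mu$ and the oddness of $v$ to compute
$$\la\mu,1\ra=O(\kappa^{2/3}),\qquad\la\mu\omega,1\ra=\int\frac{\nu\mu}\omega\dd k=O\big(\kappa^{5/3}+|\lambda||\log\kappa|\big),\qquad\la\mu\omega,\omega\ra=\int\nu\mu\dd k=2\pi\lambda+O(\kappa^{8/3}).$$
For the second integral, the identity is used only on $\omega>\kappa$. Since $|\lambda|^{1/2}|\log\kappa|\lesssim\kappa^{1/3}$, we obtain
$$\la Mp,p'\ra=2\pi\lambda\,\theta\overline{\theta'}+O\big(|p|_d|p'|_0+|p|_0|p'|_d\big).$$
This gives the upper bound. With $p'=p$ it also gives $|p|_d^2\lesssim|\la Mp,p\ra|+|p|_d|p|_0$, and the lower bound follows from Young's inequality and \eqref{eq:coer}.
\end{proof}

Given a function $\varphi$ of $k$ and $b\in\ker\LL$, we define
\begin{equation}\label{eq:sol}
p=S+\theta\omega=M^{-1}(\Pi J\varphi+b),\qquad w=J(\varphi-\mu p),\qquad\psi=p+w .
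\end{equation}
Then $\Pi w=-b$, and therefore
\begin{equation}\label{eq:sol2}
\psi=\varphi+m(p+P'w)=mP\psi+\varphi+mb .
\end{equation}
We introduce
$$A=\kappa^{-1/3}|p|_d,\qquad I_\kappa[u]=\kappa^{-2/3}\int\min\big(1,(\kappa/\omega)^{2/3}\big)|u|\,V\dd k .$$
Note that
\begin{equation}\label{eq:StA}
|S|\le A,\qquad|\theta|\le\kappa^{1/3}d^{-1/2}A\le A/\kappa,\qquad\kappa^{-2/3}|\la\mu u,1\ra|+\kappa^{-1/3}d^{-1/2}|\la\mu u,\omega\ra|\lesssim I_\kappa[u].
\end{equation}
Lemma \ref{lem:M} gives $|p|_d\lesssim\kappa^{-1/3}|\la Mp,1\ra|+d^{-1/2}|\la Mp,\omega\ra|$. With \eqref{eq:PiJ} we get
\begin{equation}\label{eq:A}
A\lesssim I_\kappa[P'J\varphi]+A^\circ,\qquad A^\circ:=\kappa^{-2/3}|\la\varphi+b,1\ra|+\kappa^{-1/3}d^{-1/2}|\la\varphi+b,\omega\ra| .
\end{equation}

\subsection{Summation over the frequencies}

We now take $\lambda=i\tau$ and let $\varphi$ and $b$ depend on $(\tau,\xi)$. By \eqref{eq:W} we have $I_y[W]\lesssim W(y)$, and thus
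\begin{equation}\label{eq:I}
\|(I_\kappa[u])_y\|_{Y_\star}\lesssim W_\star(y)\|u\|_\star .
\end{equation}
We also have the transport estimate
\begin{equation}\label{eq:transp}
\|m(k)\,u\|_\cA\lesssim\omega^{5/4}\|u\|_{Y_\star}.
\end{equation}
For $\star=\kin$ it follows from $\|m\|_{L^{4/3}_\tau}\approx\nu^{3/4}$. For $\star=\hyd$ and $\omega\le\frac12$ it follows from $\int|m|^{4/3}\dd\xi\approx\nu/|v|$, where the integral carries no weight, and from $|v|\gtrsim1$. For $\omega>\frac12$ we use $|m|\le1$ and $Y_\hyd\subset\cA$.

\begin{lem}\label{lem:sum}
Assume that $\|\varphi\|_\star\le a$ and $\|A^\circ_y\|_{Y_\star}\le aW_\star(y)$ for all $y\in\DD$. Then
$$\theta^\star=\theta\mathbf 1_{\kappa\le1/2},\qquad S^\star=S\mathbf 1_{\kappa\le1/2},\qquad w^\star=w+p\mathbf 1_{\kappa>1/2}$$
satisfy $\psi=\omega\theta^\star+S^\star+w^\star$ and the bounds \eqref{eq:decb} with constant $Ca$. Moreover $\sup_k\|(\psi-\varphi)/\omega\|_\cA\lesssim a$.
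\end{lem}

\begin{proof}
By \eqref{eq:A}, \eqref{eq:I} and Lemma \ref{lem:major}, $\|A_y\|_{Y_\star}\lesssim aW_\star(y)$. With \eqref{eq:StA} this gives the first bound of \eqref{eq:decb}, as well as $\|p\mathbf 1_{\kappa>1/2}\|_\star\lesssim a$. Next, $|\mu p|\lesssim\min(1,(\kappa/\omega)^{2/3})A$. So $\|\mu p\|_\star\lesssim a$ by \eqref{eq:bern}, and $\|w\|_\star\lesssim a$ by Lemma \ref{lem:major}. For $\star=\kin$ and $y\le\frac12$ we use $d\ge|\tau|$:
$$\|\theta_y\|_\cA\lesssim y^{1/3}\,\big\||\tau|^{-1/2}\big\|_{L^{4/3}(|\tau|\le y^{5/3})}\,\|A_y\|_{Y_\kin}\lesssim a\,y^{\frac13+\frac5{12}-\frac14}=a\,y^{1/2}.$$
Finally, by \eqref{eq:sol2},
\begin{equation}\label{eq:recon}
\frac{\psi-\varphi}\omega=m\Big(\theta^\star+\frac{S^\star_{\le\omega}}\omega\Big)+\frac m\omega\big(S^\star_{>\omega}+p\mathbf 1_{\kappa>1/2}+P'w\big).
\end{equation}
The first term is $O(a)$ in $\cA$ by \eqref{eq:decc}. By \eqref{eq:transp}, the second is $O(a\,\omega^{1/4}W_\star(\omega))=O(a)$.
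\end{proof}

The lemma applies to orthogonal sources. Indeed, let $\Pi n=0$, $\varphi=mn$ and $b=0$. Then $\Pi\varphi=-\Pi(\mu n)$, so $A^\circ\lesssim I_\kappa[n]$ by \eqref{eq:StA}. By \eqref{eq:I} and \eqref{eq:transp},
\begin{equation}\label{eq:orth}
\|\varphi\|_\star+\sup_y\frac{\|A^\circ_y\|_{Y_\star}}{W_\star(y)}+\sup_k\|\varphi/\omega\|_\cA\lesssim\|n\|_\star .
\end{equation}

\subsection{The hydrodynamic regime}

The space $\HH$ is not stable under truncation in time. We therefore solve on the whole time line, and then study the value at $t=0$.

\begin{lem}\label{lem:trace}
Let $f=\theta+(S+w)/\omega$ on $\R^2\times\T$, where $(\theta,S,w)$ satisfies \eqref{eq:decb} for $\star=\hyd$, and $\sup_k\|f(k)\|_\cA\le a$. Then $\|\theta|_{t=0}\|_{Z_\hyd}+\|g|_{t=0}\|_{Z_\kin}\lesssim a$.
\end{lem}

\begin{proof}
The value at $t=0$ is obtained by integrating in $\tau$. On $|\xi|^{3/5}>y/2$, the $L^4$ norm of $\theta|_{t=0}$ is at most $a\sum_{y'\ge y}W_\hyd(y')/y'\lesssim aW_\hyd(y)/y$. For $\omega>y$, H\"older's inequality in $\xi$ and \eqref{eq:decc} give
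$$\big\|g|_{t=0}\big\|_{L^1(|\xi|\le y^{5/3})}\lesssim\frac1\omega\Big(\|S_{\le y}\|_\cA+y^{5/4}\|S_{>y}+w(k)\|_{Y_\hyd}\Big)\lesssim\frac{ay}\omega .$$
For every $k$, the $L^1$ norm over all $\xi$ is $O(a)$. It remains to note that $\int_{\omega>y}y\,\omega^{-2}\dd k\lesssim1$ and $\int\min(1,y/\omega)\dd k\lesssim y^{3/4}$.
\end{proof}

We produce a prescribed temperature at $t=0$ by means of a heat source acting at negative times.

\begin{lem}\label{lem:lift}
There is $\xi_0>0$ with the following property. If $\theta_\circ\in Z_\hyd$ has spectrum in $|\xi|\le\xi_0$, then \eqref{eq:lin} with $n=0$ has a solution on $t>0$ such that
$$\Nt f+\|f(0)-\theta_\circ\|_{Z_\kin}\lesssim\|\theta_\circ\|_{Z_\hyd}.$$
\end{lem}

\begin{proof}
Let $\omega^*\in\ker\LL$ satisfy $\la\omega^*,1\ra=0$ and $\la\omega^*,\omega\ra=1$, and let $\Lambda=|\xi|^{8/5}$. For $c\in Z_\hyd$ to be chosen, we apply \eqref{eq:sol} with
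$$\varphi=0,\qquad b=\frac{\Lambda\,c(\xi)}{(\Lambda-i\tau)(1-i\tau)}\,\omega^* .$$
By \eqref{eq:sol2}, $f=\psi/\omega$ solves \eqref{eq:lin} with the source $b$, which is supported in $t\le0$.

On the block $|\xi|^{3/5}\approx y'$ we have $\Lambda\approx y'^{8/3}$ and $d\gtrsim\min(1,|\tau|)+y'^{8/3}$. Hence
$$\int\sup_{|\xi|^{3/5}\approx y'}\frac{d^{-1/2}\Lambda}{|\Lambda-i\tau||1-i\tau|}\dd\tau\lesssim y'^{4/3}.$$
Since $\frac3{10}<\frac13$, we deduce from \eqref{eq:W} that
$$\|A_y^\circ\|_{Y_\hyd}\lesssim\|c\|_{Z_\hyd}\,y^{-1/3}\sum_{y'\le y}y'^{1/3}W_\hyd(y')\lesssim\|c\|_{Z_\hyd}W_\hyd(y).$$
Lemmas \ref{lem:sum} and \ref{lem:trace} therefore apply with $a\lesssim\|c\|_{Z_\hyd}$. It remains to arrange that $\theta^\hyd|_{t=0}=\theta_\circ$.

Let $\Gamma(\lambda,\xi)$ be the coefficient of $\omega$ in $p^*=M^{-1}\omega^*$. Then $|\Gamma|=|\la Mp^*,p^*\ra|$, so Lemma \ref{lem:M} gives $|\Gamma|\gtrsim|p^*|_d^2\ge d|\Gamma|^2$. It also gives $1=\la Mp^*,\omega\ra\lesssim|p^*|_d\,d^{1/2}$. Hence $|\Gamma|\approx1/d$. The function $\Gamma(\cdot,\xi)$ is bounded and continuous in $\re\lambda\ge0$, and holomorphic inside. By the residue theorem,
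$$\frac1{2\pi}\int_\R\frac{\Lambda\,\Gamma(i\tau,\xi)}{(\Lambda-i\tau)(1-i\tau)}\dd\tau=\frac\Lambda{1-\Lambda}\big(\Gamma(\Lambda,\xi)-\Gamma(1,\xi)\big).$$
For small $\xi$, the region $\kappa>\frac12$ lies in $|\tau|\ge\frac14$ and contributes $O(\Lambda)$ to this integral. Also $d\approx\Lambda$ at $\lambda=\Lambda$. Thus $\theta^\hyd|_{t=0}=\beta(\xi)c(\xi)$, where $\beta=\Lambda\Gamma(\Lambda,\xi)+O(\Lambda)$ satisfies $|\beta|\approx1$ for $|\xi|\le\xi_0$, if $\xi_0$ is small. We take $c=\theta_\circ/\beta$.
\end{proof}

\subsection{The kinetic regime}

\begin{lem}\label{lem:kinetic}
Let $g_\circ\in Z_\kin$ and $n\in\KK$ with $\Pi n=0$. Then \eqref{eq:lin} has a solution on $t>0$ with $f(0)=g_\circ$ and $\Nt f\lesssim\|g_\circ\|_{Z_\kin}+\|n\|_\kin$.
\end{lem}

\begin{proof}
The Hilbert transform is bounded on $L^2\cap L^4$, so we may replace $n$ by $n\mathbf 1_{t>0}$. We apply \eqref{eq:sol} with
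$$b=0,\qquad\varphi=mn+\varphi_\circ,\qquad\varphi_\circ=\frac{\omega g_\circ}{z+\nu}.$$
Then $f=\psi/\omega$ solves \eqref{eq:lin} on $\R^2$ with the additional source $\delta_{t=0}\,g_\circ$. The term $mn$ is covered by \eqref{eq:orth}. We check the hypotheses of Lemma \ref{lem:sum} for $\varphi_\circ$, assuming $\|g_\circ\|_{Z_\kin}=1$.

First, $\|\varphi_\circ(k)\|_{Y_\kin}\lesssim\omega(\nu^{-1/2}+\nu^{-3/4})\lesssim\omega^{-1/4}$. This also bounds the block $y=1$ of $A^\circ$. Next, $V\varphi_\circ=mg_\circ/\omega$, so on a block $y\le\frac12$,
$$A^\circ\lesssim I_\kappa[\varphi_\circ]+y^{-2/3}\int_{\omega>y}|g_\circ|\frac{\dd k}\omega+y^{-5/3}\int\min\big(1,(y/\omega)^{5/3}\big)|g_\circ|\dd k+y^{-1/3}d^{-1/2}\Big|\int g_\circ\dd k\Big| .$$
The first term is bounded by \eqref{eq:I}. The block is contained in $\{|\tau|,|\xi|\le y^{5/3}\}$. On it, the $L^2_\tau\cap L^4_\tau$ norms of $1$ and of $d^{-1/2}$ are $O(y^{5/12})$ and $O(y^{-2/3})$. The $Y_\kin$ norms of the three other terms are therefore at most of order
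$$y^{-\frac23+\frac5{12}},\qquad y^{-\frac53+1+\frac5{12}},\qquad y^{-\frac13-\frac23+\frac34},$$
and each of these equals $y^{-1/4}$. Lemma \ref{lem:sum} applies.

We now show that $\psi$ vanishes for $t<0$. For a.e.\ $\xi$, the function $\varphi$ belongs to $L^1(W_\kin V\dd k;L^2_\tau)$, and it is supported in $t\ge0$. It is thus a limit in that space of finite sums of products $\varphi_1(i\tau)\varphi_2(k)$, with $\varphi_2\in H$ and $\varphi_1$ in the Hardy space $H^2$ of the right half-plane. At fixed $\xi\ne0$, the map $\varphi\mapsto\psi$ is holomorphic in $\lambda$ and strongly continuous up to the boundary. By Lemmas \ref{lem:major} and \ref{lem:M}, it is bounded uniformly in $\lambda$, both on $H$ and on $L^1(W_\kin V\dd k)$. Hence $\la\psi,\zeta\ra$ belongs to $H^2$ for every $\zeta\in L^\infty(\T)$, and the Paley--Wiener theorem gives the claim.

Finally, $(\psi-\varphi_\circ)/\omega$ is bounded in $\cA$ and vanishes for $t<0$. It is continuous, so it vanishes at $t=0$. For $t>0$, the function $\varphi_\circ/\omega$ coincides with $\exp(-\nu|t|)\,g_\circ(x-vt,k)$, which is bounded in $\cA$. This provides the required extension of $f$ and shows that $f(0)=g_\circ$.
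\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

Uniqueness follows from Gr\"onwall's lemma, because $f\mapsto\omega V\LL(\omega f)$ is bounded on $L^\infty$. For existence, write $n=n^\hyd+n^\kin$ for $t>0$. Applying $I-\Pi$, we may assume that $\Pi n^\star=0$. We construct $f=f^1+f^2+f^3$.

By \eqref{eq:orth} and Lemma \ref{lem:sum}, there is a solution $f^1$ on the whole time line with source $n^\hyd$. By Lemma \ref{lem:trace}, $f^1(0)=\theta^1+g^1$ with $\theta^1\in Z_\hyd$ and $g^1\in Z_\kin$. Let $f^2$ be given by Lemma \ref{lem:lift} for the data $\theta^2=\mathbf 1_{|\xi|\le\xi_0}(\theta_\circ-\theta^1)$. The part of the initial data that is still missing is
$$\mathbf 1_{|\xi|>\xi_0}(\theta_\circ-\theta^1)+g_\circ-g^1-\big(f^2(0)-\theta^2\big).$$
It belongs to $Z_\kin$. Indeed, for its first term only $y\ge\xi_0^{3/5}$ matters in the norm, and the $Z_\hyd$ norm controls the $L^1_\xi$ norm. Let $f^3$ be given by Lemma \ref{lem:kinetic} with this data and the source $n^\kin$. Adding the three estimates concludes the proof. \qed

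\section{The limit equation}\label{scn:lim}

In this section we prove Proposition \ref{prop:limit}. We use the symbols
$$\omega=\tfrac12|q|,\qquad\nu=\nu_0|q|^{5/3},\qquad z=i\big(\tau+\tfrac12\sgn(q)\xi\big),\qquad m=\frac\nu{z+\nu},\qquad\mu=1-m .$$
The weight $W_0$ satisfies \eqref{eq:W}, and $\sum_{y\in2^\Z}y^{1/4}W_0(y)<\infty$. The inequalities \eqref{eq:module}, \eqref{eq:bern} and \eqref{eq:transp} hold for $\cA_0$ and $Y_0$, for all $y\in2^\Z$ and $q\ne0$. The first holds because the class of test functions $\zeta$ is invariant under translations. For the bounds on $\|u_y\|_{\cA_0}$ and $\|mu\|_{\cA_0}$, let $\zeta$ approximate a multiple of $\mathbf 1_{|\xi|\le y^{5/3}}$ or of $|m|$.

\subsection{The linear problem}

Let $\theta\in\B$ and $n$ with $\|n\|_0<\infty$ be given, and set $p=s+\omega\theta$. The first equation of \eqref{eq:fast} is equivalent to
\begin{equation}\label{eq:limw}
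\widehat w=m\widehat n-\mu\widehat p,\qquad\text{that is,}\qquad\omega\widehat f=m(\widehat p+\widehat n).
\end{equation}
Thus $\widehat n-\widehat w=\mu(\widehat n+\widehat p)$. We have $\re\mu=|\mu|^2$. The measure $\widehat\theta$ is carried by $\tau=0$, where $\mu(-q)=\overline{\mu(q)}$. The constraint in \eqref{eq:fast} therefore reads
$$\widehat s\int_\R\frac{\mu\dd q}{|q|^{1/3}}=-\int_\R\frac{\mu\,\widehat n\dd q}{|q|^{1/3}}-\widehat\theta\int_0^\infty q^{2/3}|\mu|^2\dd q .$$
As in Lemma \ref{lem:M}, the real part of the first integral is at least $c\kappa^{2/3}$. The last integral is $O(\kappa^{5/3})$. This determines $s$, and \eqref{eq:mu} and \eqref{eq:W} give
$$\|s_y\|_{Y_0}\lesssim W_0(y)\big(\|n\|_0+\|\theta\|_\B\big).$$
We then bound $w$ by \eqref{eq:limw} and \eqref{eq:bern}. We bound $f$ as in \eqref{eq:recon}, by writing $f=m(\theta+s_{\le\omega}/\omega)+m(s_{>\omega}+n)/\omega$. So \eqref{eq:fast} has exactly one solution $(s,f)$ of finite size. It is linear in $(\theta,n)$, it is independent of $r$ if $n$ is, and
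\begin{equation}\label{eq:limlin}
\operatorname{size}(s,f)\lesssim\|\theta\|_\B+\|n\|_0 .
\end{equation}

Assume that $n$ is independent of $r$, and split the flux by linearity as $\JJ_0[\theta]+\JJ_1[n]$. At $\tau=0$,
$$|m|\lesssim\min\big(1,(|q|/\kappa)^{5/3}\big),\qquad m(q)-m(-q)=\frac{-i\xi\nu}{\nu^2+\xi^2/4}\quad(q>0).$$
For $\theta=0$, formula \eqref{eq:limw} gives
$$2\pi\widehat{\JJ_1[n]}=\int_\R m\,\widehat n\,\frac{\dd q}q+\widehat s\int_0^\infty\big(m(q)-m(-q)\big)\frac{\dd q}q .$$
The last integral is bounded uniformly in $\xi$. By \eqref{eq:W} we obtain
\begin{equation}\label{eq:J1}
\|\JJ_1[n]_y\|_{Y_0}\lesssim W_0(y)\|n\|_0 .
\end{equation}

For $n=0$ we have $\widehat f=m(\widehat\theta+2\widehat s/|q|)$. For $j=0,1,2$, the substitution $q=(|\xi|/2\nu_0)^{3/5}q'$ gives
$$I_j:=\int_0^\infty\frac{\nu\,q^{-j}\dd q}{\nu^2+\xi^2/4}=\frac2{|\xi|}\Big(\frac{|\xi|}{2\nu_0}\Big)^{\frac35(1-j)}\frac{3\pi/10}{\sin\big((8-3j)\pi/10\big)} .$$
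The constraint reads $I_1\widehat\theta+2I_2\widehat s=0$. The Fourier transform of $\partial_x\JJ_0[\theta]$ is therefore
$$\frac{\xi^2}{4\pi}\Big(I_0-\frac{I_1^2}{I_2}\Big)\widehat\theta=D|\xi|^{8/5}\widehat\theta,$$
with $D$ as in \eqref{eq:frac}. This proves (b). The negative correction $-I_1^2/I_2$ is the effect of the second collision invariant that was observed in \cite{MM}.

\subsection{The nonlinear problem}

The splitting \eqref{eq:para} bounds $\|sg'\|_0$ exactly as in Proposition \ref{prop:nl}. Let $(\theta,s,f)$ and $(\theta',s',f')$ have $\B$ norms and sizes at most $\eta\le1$. The corresponding functions \eqref{eq:fastn} then satisfy
\begin{equation}\label{eq:limnl}
\|n\|_0\lesssim\eta^2,\qquad\|n-n'\|_0\lesssim\eta\,\big(\|\theta-\theta'\|_\B+\operatorname{size}(s-s',f-f')\big).
\end{equation}
Suppose that both are profiles and that $\eta=\delta_0$ is small. We insert \eqref{eq:limlin}, applied to the difference, and absorb the last term:
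\begin{equation}\label{eq:limlip}
\|n-n'\|_0\lesssim\delta_0\|\theta-\theta'\|_\B .
\end{equation}
With $\theta=\theta'$ this gives the uniqueness in (a). For existence, let $\|\theta\|_\B\le\delta_1\ll\delta_0$. Solve \eqref{eq:fast} for a given $n$, and then evaluate \eqref{eq:fastn}. By \eqref{eq:limlin} and \eqref{eq:limnl}, this is a contraction on the set of $r$-independent $n$ with $\|n\|_0\le\delta_1$. Its fixed point is a profile of size $O(\delta_1)$, which proves (a).

Finally, let $u$ be the difference of two solutions as in (c). It satisfies
$$\partial_tu+D(-\partial_x^2)^{4/5}u=-\partial_x\JJ_1[n-n'],\qquad u(0)=0 .$$
We apply Duhamel's formula on the block $|\xi|\approx y^{5/3}$. By \eqref{eq:J1} and \eqref{eq:limlip},
$$\|u_y(t)\|_{Y_0}\lesssim y^{\frac53-\frac83}\,W_0(y)\,\delta_0\sup_{t'}\|u(t')\|_\B .$$
Hence $\sup_t\|u(t)\|_\B\lesssim\delta_0\sup_t\|u(t)\|_\B$, and $u=0$ if $\delta_0$ is small. \qed

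\appendix

\section{Estimates on the collision kernels}

\begin{lem}\label{lem:kernel}
For $0\le b<\frac12$ and $i=1,2$, one has $P_i(\omega^{-b})\le C_b\,\omega^{-b/3}$. Moreover, uniformly over the weights that satisfy \eqref{eq:W}:
\begin{itemize}
\item[(i)] $P_iW\lesssim\omega^{2/15}W$;
\item[(ii)] if $P_i^\sharp$ is obtained by replacing $K_i$ with $K_i\mathbf 1_{K_i>N}$, and $N$ is large enough, then $(P_1^\sharp+2P_2^\sharp)W\le W/2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $k,k_*\in(0,2\pi)$, and write $c=\cos\frac k2$, $c_*=\cos\frac{k_*}2$, $\omega_*=\omega(k_*)$. Since $|c+c_*|\ge\frac12|c^2-c_*^2|=\frac12|\omega^2-\omega_*^2|$, we have
\begin{equation}\label{eq:cc}
|c+c_*|\gtrsim\omega_*^2\qquad\text{if }\omega_*\ge2\omega .
\end{equation}

\emph{The kernel $K_2$.} We use $K_2\le(\omega\omega_*)^{-1/2}$ for $\omega_*\le2\omega^{1/3}$. Elsewhere $K_2\lesssim\omega_*^{-2}$ by \eqref{eq:cc}. This gives $\int K_2\,\omega_*^{-b}\dd k_*\lesssim\omega^{-(1+b)/3}$.

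\emph{The kernel $K_1$.} Let $u=4\omega\omega_*/(c+c_*)^2$. Then $F_-=4\omega\omega_*(1-u)/u$, and $K_1$ is supported in $u<1$. On the interval of $k_*$ where $c+c_*>0$,
$$2\,\partial_{k_*}\log u=\frac{c_*}{\omega_*}+\frac{2\omega_*}{c+c_*}\ge\frac{c_*}{\omega_*}+\frac{2\omega_*}{1+c_*}=\frac{2-c_*}{\omega_*}\ge\frac1{\omega_*}.$$
The interval where $c+c_*<0$ is handled by the symmetry $(k,k_*)\mapsto(2\pi-k,2\pi-k_*)$. On each of the two intervals, $u$ is therefore a monotone function of $k_*$, and
\begin{equation}\label{eq:K1}
K_1\dd k_*\le4\Big(\frac{\omega_*}\omega\Big)^{1/2}\frac{|\mathrm du|}{\sqrt{u(1-u)}} .
\end{equation}
For $u<1$ we have $\omega_*\lesssim(\omega/u)^{1/3}$. This follows from \eqref{eq:cc} if $\omega_*\ge2\omega$, and is immediate otherwise. Hence
$$\int K_1\,\omega_*^{-b}\dd k_*\lesssim\omega^{-1/2}\int_0^1\Big(\frac\omega u\Big)^{\frac16-\frac b3}\frac{\dd u}{\sqrt{u(1-u)}}\lesssim\omega^{-(1+b)/3}.$$
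Dividing by $V\approx\omega^{-1/3}$ proves the first claim.

By \eqref{eq:W}, $W(\omega_*)/W(\omega)\le(\omega/\omega_*)^{1/5}+(\omega/\omega_*)^{3/10}$, and (i) follows. In turn, (i) gives (ii) for $\omega\le\eta$, for some small $\eta>0$ and any $N$.

Let now $\omega>\eta$. We have $W(\omega_*)/W(\omega)\le\omega_*^{-3/10}$ and $K_i\mathbf 1_{K_i>N}\le N^{-1/10}K_i^{11/10}$. Moreover
$$K_2^{1/10}\lesssim(\omega\omega_*)^{-1/20},\qquad K_1^{1/10}\lesssim\big(\omega\omega_*(1-u)\big)^{-1/20}.$$
Since $\frac3{10}+\frac1{20}<\frac12$, the bound on $K_2$ and \eqref{eq:K1} show that $\int K_i^{11/10}\omega_*^{-3/10}\dd k_*\le C_\eta$. Thus (ii) holds for $N$ large.
\end{proof}

\end{document}
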